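\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\hits}{\rightsquigarrow}

\begin{document}

\title[Nonseparable elastic spaces]{Universality of elastic Banach spaces of density $\aleph_1$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space is \emph{elastic} if one distortion bound suffices for all the spaces that embed into it. Alspach and Sar\i\ showed that separable infinite dimensional elastic spaces contain $C[0,1]$. We prove that their theorem extends to density $\aleph_1$ under Martin's Maximum and fails there under $\diamondsuit$. The counterexample is an Asplund space any two of whose isomorphs are at Banach--Mazur distance at most $9$, so it also gives a consistent negative answer to Sch\"affer's diameter problem. In ZFC we show that an infinite dimensional space with a biorthogonal system as large as its density has an isomorphism class of infinite diameter and, if elastic, contains $C(L)$ for every countable compact $L$.
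\end{abstract}

\maketitle

\section{Introduction}

Following Johnson and Odell \cite{JO}, call a Banach space $X$ \emph{$K$-elastic} if every space $Y$ isomorphic to a subspace of $X$ admits an operator $U:Y\to X$ with
$$\|y\|\le\|Uy\|\le K\|y\|\qquad(y\in Y),$$
and \emph{elastic} if this holds for some $K$. Alspach and Sar\i\ \cite{AS} proved that a separable infinite dimensional elastic space contains $C[0,1]$, and hence every separable space. It is natural to ask whether separability can be dropped. We show that at the first uncountable density this is independent of ZFC. All spaces are real, and $D(X)$ denotes the supremum of the Banach--Mazur distances between pairs of spaces isomorphic to $X$.

\begin{theorem}\label{main}
\textup{(a)} Assume Martin's Maximum, and let $X$ have density $\aleph_1$. If $X$ is elastic, then it contains an isomorphic copy of $C[0,1]$. In any case $D(X)=\infty$.

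\textup{(b)} Assume $\diamondsuit$. There is an Asplund space $X\subset\ell_\infty$ of density $\aleph_1$ with $D(X)\le 9$. It is elastic and contains neither $\ell_1$ nor $C[0,1]$.
\end{theorem}

The principle $\diamondsuit$ holds in the constructible universe. Martin's Maximum is consistent relative to a supercompact cardinal, and it implies the Proper Forcing Axiom (PFA) \cite{FMS}.

Elasticity was introduced to attack the question of Sch\"affer \cite{S} whether $D(X)=\infty$ for every infinite dimensional $X$. The link is that an equivalent norm on a subspace extends to an equivalent norm on the whole space. Thus if $D(X)<K$, every isomorph of $X$ is $K$-elastic. Johnson and Odell answered Sch\"affer's question positively for separable spaces. Godefroy \cite{G} did so for subspaces of $\ell_\infty$ containing an uncountable $\omega$-independent set and, under Martin's Maximum, for all infinite dimensional subspaces of $\ell_\infty$. The general question is recorded as open in \cite{FNY}. Theorem~\ref{main} shows that it too is undecidable for density $\aleph_1$.

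Without additional axioms we prove the following.

\begin{theorem}\label{zfc}
Let $X$ be infinite dimensional. Suppose that $X$ has a biorthogonal system of cardinality $\dens X$, or that $\dens X$ is a strong limit cardinal.

\textup{(a)} If $X$ is elastic, then $C(L)$ embeds into $X$ for every countable compact space $L$.

\textup{(b)} There is no $K$ such that every isomorph of $X$ is $K$-elastic. In particular $D(X)=\infty$.
\end{theorem}

The hypothesis holds for every space with a Markushevich basis, so for all reflexive and all weakly compactly generated spaces. For separable $X$, part (b) is the theorem of \cite{JO}, and part (a) is equivalent to that of \cite{AS} by a result of Bourgain (see \cite[Theorem 4]{AS}). We therefore only treat uncountable densities. We do not know whether (a) can be strengthened to $C[0,1]$ in ZFC, or whether ZFC alone yields a space of larger density with the properties $D(X)<\infty$ or ``elastic without $C[0,1]$''.

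The positive results follow the plan of \cite{JO} and \cite{AS}: build trees of increasing rank, restore their constants by renorming, and finish with an index argument. Two things change. The ranks must now exhaust $(\dens X)^+$, so uncountably many trees have to be combined at once. Also, the ambient basis used in those papers to separate the trees is no longer available. Section 2 replaces the basis by approximate biorthogonality and proves Theorem~\ref{zfc}(b). Section 3 contains the index argument and a selection lemma for trees, and Section 4 gives the embeddings. Section 5, which can be read independently, constructs the example. Martin's Maximum is used only through PFA and the following result.

\begin{theorem}[Todorcevic \cite{T}]\label{tod}
Under Martin's Maximum every nonseparable Banach space has an uncountable biorthogonal system.
\end{theorem}

\section{Almost biorthogonal systems in elastic spaces}

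In Sections 2--4, $X$ has density $\kappa>\aleph_0$.

\begin{definition}
Let $\mathcal A$ be a subset of the unit ball of $\ell_\infty(\Gamma)$. An \emph{$\eps$-realization} of $\mathcal A$ in $X$ consists of a linear map $J:\spn\mathcal A\to X$ that is bounded on $\mathcal A$ and a bounded operator $F:X\to\ell_\infty(\Gamma)$ such that
$$\|FJa-a\|\le\eps\qquad(a\in\mathcal A).$$
The set $\mathcal A$ is \emph{realizable} if it has an $\eps$-realization for every $\eps>0$.
\end{definition}

Realizability does not depend on the choice of an equivalent norm. Elasticity enters our proofs only through the next lemma.

\begin{lemma}\label{tight}
Let $X$ be $K$-elastic, let $\mathcal A$ be realizable and let $0<\eps\le1$. Then $\mathcal A$ has an $\eps$-realization $(J,F)$, which we call \emph{tight}, with the following properties.
\begin{itemize}
\item[(i)] $\|F\|\le1$, and $\|a\|-\eps\le\|Ja\|\le2K$ for $a\in\mathcal A$.
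\item[(ii)] For each $g\in X^*$ there is $\nu\in\ell_\infty(\Gamma)^*$ with $\|\nu\|\le K\|g\|$ and $|g(Ja)-\nu(a)|\le K\eps\|g\|$ for $a\in\mathcal A$.
\item[(iii)] Given disjoint sets $\Gamma_i\subset\Gamma$ $(i\in I)$ and $g\in X^*$, there is a countable set $I_g\subset I$ such that $|g(Ja)|\le K\eps\|g\|$ whenever $a\in\mathcal A$ is supported on finitely many $\Gamma_i$ with $i\notin I_g$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an $\eps$-realization $(J_0,F_0)$ and $\eta>0$ with $\eta\|J_0a\|\le\eps$ on $\mathcal A$. The norm $p(x)=\max\{\eta\|x\|,\|F_0x\|\}$ is equivalent to the given one, so there is $U:X\to X$ with $p(x)\le\|Ux\|\le Kp(x)$. Put $J=UJ_0$. By injectivity of $\ell_\infty(\Gamma)$, extend $F_0U^{-1}$ from $UX$ to a contraction $F$ on $X$. Then $FJ=F_0J_0$ and $p(J_0a)\le1+\eps$ on $\mathcal A$, which gives (i).

By the Hahn--Banach theorem, $gU=\eta h+\nu F_0$ for some $h\in X^*$ and $\nu\in\ell_\infty(\Gamma)^*$ with $\|h\|+\|\nu\|\le K\|g\|$. Evaluating at $J_0a$ gives (ii). Finally, $\nu$ vanishes on $\ell_\infty(\Gamma_i)$ for all but countably many $i$, which gives (iii).
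\end{proof}

\begin{definition}
A separable space $Y$ is \emph{abundant} in $X$ if there is $C$ with the following property. For every $\Phi\subset B_{X^*}$ with $|\Phi|<\kappa$ and every $\eps>0$, there is $J:Y\to X$ with $\|y\|\le\|Jy\|\le C\|y\|$ for $y\in Y$ and $\|\phi J\|\le\eps$ for $\phi\in\Phi$.
\end{definition}

Abundance passes to subspaces and to isomorphs of $Y$.

\begin{lemma}\label{line}
If $X$ is elastic and satisfies the hypothesis of Theorem~\ref{zfc}, then $\R$ is abundant in $X$.
\end{lemma}

\begin{proof}
Given $\Phi$, let $\lambda=|\Phi|+\aleph_0<\kappa$. If $\kappa$ is a strong limit, then $|\ell_\infty(\Phi)|\le2^\lambda<\kappa$, so $\Phi$ annihilates a nonzero vector.

Otherwise the pigeonhole principle gives a biorthogonal system $(x_i,f_i)_{i<\lambda^+}$ with $\|x_i\|=1$ and $\sup\|f_i\|<\infty$. Thus the set of unit vectors $e_i$ of $\ell_\infty(\lambda^+)$ is realizable. Take a tight $\eps$-realization and $i\notin\bigcup_{\phi\in\Phi}I_\phi$. Then $\|Je_i\|\ge1-\eps$ and $|\phi(Je_i)|\le K\eps$ for all $\phi\in\Phi$.
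\end{proof}

We view an element of $\ell_\infty(I\times\N)$ as a family of \emph{rows} in $\ell_\infty$ indexed by $I$. The following is a version of Mazur's construction of basic sequences.

\begin{lemma}\label{mazur}
Let $Y\subset\ell_\infty$ be abundant in $X$. The set of vectors in $\ell_\infty(\kappa\times\N)$ having one row in $B_Y$ and all other rows zero is realizable.
\end{lemma}

\begin{proof}
Fix $0<\eps\le1$. We choose $J_\xi:Y\to X$ and $F_\xi:X\to\ell_\infty$ with $\|F_\xi\|\le3$ by recursion on $\xi<\kappa$. Let $Z$ be the closed span of the $J_\eta Y$, $\eta<\xi$. Let $\Phi\subset B_{X^*}$ have fewer than $\kappa$ elements, be $1$-norming for $Z$, and contain the coordinates of $F_\eta/3$ for $\eta<\xi$. Take $J_\xi$ as in the definition of abundance, for $\Phi$ and $\eps/3$. If $z\in Z$ and $\|y\|=1$, then
$$\|z+J_\xi y\|\ge\max\{1-\|z\|,\ \|z\|-1/3\}\ge1/3.$$
Hence $z+J_\xi y\mapsto y$ extends to an operator $F_\xi:X\to\ell_\infty$ of norm at most $3$. Now $F_\xi J_\xi$ is the inclusion, and $\|F_\eta J_\xi\|\le\eps$ for all $\eta\ne\xi$.
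\end{proof}

When $T$ is a tree and $s\in T$, we write $\one_s\in\ell_\infty(T)$ for the indicator of $\{t:t\succeq s\}$. The norm in the next proof is modelled on the renorming used in \cite{JO} to make $n$ successive blocks unconditional.

\begin{proof}[Proof of Theorem~\ref{zfc}\textup{(b)}]
Suppose every isomorph of $X$ is $K$-elastic, and fix $n>8K$.

Choose increasing closed subspaces $X_\xi$ $(\xi<\kappa)$ with dense union, $X_0=0$ and $\dens X_\xi\le|\xi|+\aleph_0$. Choose increasing sets $\Phi_\xi\subset B_{X^*}$ containing $0$, with $|\Phi_\xi|\le|\xi|+\aleph_0$, such that for $\eta<\xi$:
\begin{itemize}
\item[($\alpha$)] $\Phi_\xi\cap X_\eta^\perp$ is $1$-norming for $X_\xi/X_\eta$;
\item[($\beta$)] each $f\in\Phi_\xi$ equals $2f'+h$, where $f'\in\Phi_\xi\cap X_\eta^\perp$ and $h$ lies in the weak$^*$ closed absolutely convex hull of $\Phi_\eta$.
\end{itemize}
To arrange ($\beta$), note that $\Phi_\eta$ is $1$-norming for $X_\eta$, so every $f\in B_{X^*}$ agrees on $X_\eta$ with some such $h$. Close $\Phi_\xi$ under the operations $f\mapsto(f-h)/2$.

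For an interval $I=(\eta,\xi]$ put $\|x\|_I=\sup\{|f(x)|:f\in\Phi_\xi\cap X_\eta^\perp\}$. Let $q(x)$ be the supremum of $\sum_I\|x\|_I$ over all families of at most $n$ disjoint intervals. Then $\|x\|\le q(x)\le n\|x\|$.

Suppose that $\beta_0<\dots<\beta_n$, that $y_j\in X_{\beta_j}$, and that $|f(y_j)|\le\delta$ for $f\in\Phi_{\beta_{j-1}}$. Put $w=\sum_{j=1}^n(-1)^jy_j$. We claim that
\begin{equation}\label{unc}
q\Big(\sum_{j=1}^ny_j\Big)\le4q(w)+5n^2\delta .
\end{equation}
Let $I_j=(\beta_{j-1},\beta_j]$. If $I$ misses $I_j$, then $\|y_j\|_I\le\delta$. If $I$ meets $I_j$, then
$$\|y_j\|_I\le2\|y_j\|_{I\cap I_j}+\delta\le2\|w\|_{I\cap I_j}+2n\delta+\delta .$$
For the first inequality, use ($\alpha$) to cut $I$ at $\beta_j$ and then ($\beta$) to cut it at $\beta_{j-1}$. The second holds because $I\cap I_j$ misses every other $I_l$. When $I$ runs over at most $n$ disjoint intervals, the nonempty sets $I\cap I_j$ are at most $2n$ disjoint intervals. Summing gives \eqref{unc}.

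Let $T$ be the tree of sequences in $\kappa$ of lengths $1,\dots,n$. Let $\mathcal A\subset\ell_\infty(T)$ consist of all $\one_s$ together with
$$\frac1n\sum_{s\preceq t}\one_s\quad\text{and}\quad\sum_{s\preceq t}(-1)^{|s|}\one_s\qquad(|t|=n).$$
By Lemmas~\ref{line} and \ref{mazur}, for each $\eps>0$ there is a bounded system $(x_s,f_s)_{s\in T}$ with $f_s(x_s)=1$ and $|f_s(x_t)|\le\eps$ for $s\ne t$. The maps $\one_s\mapsto x_s$ and $x\mapsto(\sum_{s\preceq t}f_s(x))_{t\in T}$ form an $n^2\eps$-realization of $\mathcal A$. So $\mathcal A$ is realizable.

Take a tight $\eps$-realization $(J,F)$ of $\mathcal A$ in the $K$-elastic space $(X,q)$, and put $\beta_0=0$. By Lemma~\ref{tight}(iii) we can successively choose $t_j$, $\beta_j$ and $y_j\in X_{\beta_j}$ so that $t_1\prec\dots\prec t_n$, the $\beta_j$ increase, $|f(J\one_{t_j})|\le K\eps$ for $f\in\Phi_{\beta_{j-1}}$, and $q(y_j-J\one_{t_j})\le\eps$. Lemma~\ref{tight}(i) and \eqref{unc} give
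$$n(1-2\eps)\le4(2K+n\eps)+5n^2(K+1)\eps .$$
Letting $\eps\to0$ yields $n\le8K$, a contradiction.
\end{proof}

\section{An ordinal index for uncountable densities}

For $1\le\alpha<\kappa^+$ let $T_\alpha$ be the tree of nonempty finite sequences
$$t=((\beta_1,\xi_1),\dots,(\beta_n,\xi_n)),\qquad\alpha>\beta_1>\dots>\beta_n,\quad\xi_k<\kappa .$$
It has cardinality $\kappa$. We write $|t|=n$, call $r(t)=\beta_n$ the rank of $t$, and let $t^-$ be $t$ with its last term removed. Put $r(\emptyset)=\alpha$, and let $S(u)$ be the set of immediate successors of $u$. In a disjoint union $\bigsqcup_iT_{\alpha_i}$, each tree keeps its own empty sequence $\emptyset_i$.

An \emph{embedding} of trees is an injection $\pi$ that preserves length and satisfies $\pi(t^-)=\pi(t)^-$ when $|t|>1$. A subtree $T'\subset T_\alpha$ is \emph{full} if for all $u\in T'\cup\{\emptyset\}$ and $\beta<r(u)$, there are $\kappa$ elements of $T'\cap S(u)$ of rank at least $\beta$. We use three elementary facts.
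\begin{itemize}
\item[(T1)] $T_\alpha$ embeds into each of its full subtrees. (Define $\pi$ level by level, keeping $r(\pi t)\ge r(t)$.)
\item[(T2)] If $\alpha$ is a limit, then $T_\alpha$ embeds into $\bigsqcup_{0<\beta<\alpha}T_\beta$.
\item[(T3)] Split $T_\beta$ into $\kappa$ mutually incomparable copies $C_\xi$ of itself by partitioning the values of $\xi_1$. Place $C_\xi$ above the $\xi$th node $v_\xi$ of $T_1$. Then $T_{\beta+1}$ embeds into the resulting tree $T_\beta^*$.
\end{itemize}

The next lemma is Bourgain's index argument \cite{B}. Separable versions for sums of spaces appear in \cite[Theorem 14]{AS} and \cite{BC}.

\begin{lemma}\label{index}
Let $Y^1\subset Y^2\subset\cdots$ be subspaces with dense union in a separable space $Y$, and let $C<\infty$. Suppose that for every $\alpha<\kappa^+$ and every decreasing sequence $b=(\beta_1,\dots,\beta_n)$ of ordinals below $\alpha$ we are given $J^\alpha_b:Y^n\to X$ of norm at most $C$. Suppose also that $J^\alpha_b$ extends $J^\alpha_{b|k}$ for $k<n$. Then some sequence $J_n:Y^n\to X$ of these operators converges pointwise on $\bigcup_nY^n$.
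\end{lemma}

\begin{proof}
Choose $y_k\in Y^k$ so that $\{y_k:k\in\N\}\cap Y^n$ is dense in $Y^n$ for every $n$. Let $\Delta\subset X$ be dense of cardinality $\kappa$. For $b$ of length $n$ choose $\ell^\alpha(b)\in\Delta^n$ whose $k$th entry is within $2^{-n}$ of $J_b^\alpha y_k$ for each $k\le n$.

The sequences $(\ell^\alpha(b|1),\dots,\ell^\alpha(b|n))$, for all $\alpha$ and $b$, form a tree of cardinality at most $\kappa$. If it were well founded, its rank function would be bounded below $\kappa^+$. But by induction on $\beta_n$, the node coming from $b$ would have rank at least $\beta_n$. Hence there is an infinite branch $(\ell_m)$.

Let $J_n$ be an operator $J^\alpha_b$ that produces $(\ell_1,\dots,\ell_n)$. For $k\le m\le n$, the vector $J_ny_k$ is within $2^{-m}$ of the $k$th entry of $\ell_m$. So $(J_ny_k)_n$ converges for each $k$, and the uniform bound finishes the proof.
\end{proof}

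For the rest of this section let $\kappa=\aleph_1$ and $T=\bigsqcup_{i\in I}T_{\alpha_i}$ with $|I|\le\aleph_1$. For each $u\in T\cup\{\emptyset_i:i\in I\}$ of positive rank, fix an ultrafilter $\mathcal U_u$ on $S(u)$ containing all the sets
$$A(u,\beta,\xi)=\{u^\frown(\beta',\xi')\in S(u):\beta'\ge\beta,\ \xi'\ge\xi\}\qquad(\beta<r(u),\ \xi<\omega_1).$$
Every member of $\mathcal U_u$ is uncountable. The next proof uses Todorcevic's method of elementary submodels as side conditions \cite{T2}.

\begin{lemma}[PFA]\label{select}
Let $\hits$ be a relation on $T$ such that for every $t\in T$ and every $u$ of positive rank,
\begin{itemize}
\item[(i)] $\{s\in S(u):t\hits s\}$ is finite;
\item[(ii)] $\{s\in S(u):s\hits t\}\notin\mathcal U_u$.
\end{itemize}
Then there are full subtrees $T_i'\subset T_{\alpha_i}$ such that $t\hits s$ fails for all distinct $s,t\in\bigcup_iT_i'$.
\end{lemma}

\begin{proof}
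Fix a large regular $\theta$. A \emph{model} is a countable elementary submodel of $H(\theta)$ containing $T$, $\hits$ and the map $t\mapsto t^-$. By (i), for every model $N$,
\begin{equation}\label{forward}
t,s^-\in N\ \text{ and }\ s\notin N\quad\Longrightarrow\quad t\not\hits s .
\end{equation}
A \emph{condition} is a pair $p=(a_p,\mathcal N_p)$. Here $a_p$ is a finite subset of $T$, closed under nonempty initial segments, with no instance of $\hits$ between distinct elements. The set $\mathcal N_p$ is a finite $\in$-chain of models. We also require:
\begin{itemize}
\item[(a)] for any two distinct elements of $a_p$, some $N\in\mathcal N_p$ contains exactly one of them;
\item[(b)] for each $s\in a_p$, some $N\in\mathcal N_p$ contains $s^-$ but not $s$.
\end{itemize}
Conditions are extended by enlarging both coordinates.

Let $u\in a_p\cup\{\emptyset_i:i\in I\}$, $\beta<r(u)$ and $\xi<\omega_1$. Take a model $N$ containing $p$ and $u$. By (ii) there is $s\in A(u,\beta,\xi)\setminus N$ with $s\not\hits t$ for all $t\in a_p$. By \eqref{forward}, adding $s$ and $N$ to $p$ gives a condition. So for each triple $(u,\beta,\xi)$, the conditions that either meet $A(u,\beta,\xi)$ or (when $u\in T$) have no extension containing $u$ are dense. A filter meeting these $\aleph_1$ dense sets yields the required subtrees. It remains to prove that the poset is proper.

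Let $M$ be a countable elementary submodel of a sufficiently large $H(\theta')$ containing all the objects above. Let $p\in M$ be a condition and put $N=M\cap H(\theta)$. We show that $(a_p,\mathcal N_p\cup\{N\})$ is $M$-generic. Let $E\in M$ be dense open, and let $q\in E$ extend this condition. We must find an element of $E\cap M$ compatible with $q$.

List $a_q\setminus N$ as $s_1,\dots,s_n$ in the order in which these nodes enter the models of $\mathcal N_q$. Let $N_k$ be the largest model in $\mathcal N_q$ omitting $s_k$. Then $N\subset N_k$, and by (a) and (b), $N_k$ contains $s_1,\dots,s_{k-1}$ and $s_k^-$.

Let $\mathcal F_n$ be the set of $(s_1',\dots,s_n')\in T^n$ for which some $q'\in E$ satisfies
$$a_{q'}=(a_q\cap N)\cup\{s_1',\dots,s_n'\},\qquad\mathcal N_{q'}\supset\mathcal N_q\cap N .$$
Let $\mathcal F_{k-1}$ be the set of $\bar s\in T^{k-1}$ such that $\{s\in S(u):\bar s^\frown s\in\mathcal F_k\}$ is infinite for some $u$. All these sets belong to $N$. By downward induction, $(s_1,\dots,s_k)\in\mathcal F_k$ for each $k$. Indeed, the set $\{s\in S(s_k^-):(s_1,\dots,s_{k-1},s)\in\mathcal F_k\}$ belongs to $N_k$ and has an element outside $N_k$, so it is infinite. Thus $\emptyset\in\mathcal F_0$.

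Now choose $s_1',\dots,s_n'\in N$ in turn, with $(s_1',\dots,s_k')\in\mathcal F_k$ and $s_j\not\hits s_k'$ for all $j$. This is possible because at each step $N$ contains infinitely many candidates in a single set $S(u)$, and (i) excludes only finitely many of them. By \eqref{forward} applied to $N_j$, also $s_k'\not\hits s_j$. Take $q'\in E\cap M$ witnessing that $(s_1',\dots,s_n')\in\mathcal F_n$. Since $q'\in N$, the coordinatewise union of $q$ and $q'$ is a condition.
\end{proof}

\section{Spaces of continuous functions in nonseparable elastic spaces}

Throughout this section $X$ is $K$-elastic. We begin with a nonseparable counterpart of the $c_0$-sum theorem of \cite{AS}. It makes no assumption about bases.

\begin{proposition}\label{sum}
If each $Y_n$ is abundant in $X$, then so is $(\sum_nY_n)_{c_0}$.
\end{proposition}

\begin{proof}
Regard each $Y_n$ as a subspace of $\ell_\infty$. For a tree $T$ and $m\ge0$, let $\mathcal A_m(T)\subset\ell_\infty(T\times\N)$ consist of the vectors $a=(a_t)_{t\in T}$ such that $a_t\in B_{Y_{m+|t|}}$ and $\{t:a_t\ne0\}$ is a finite chain. An embedding $\pi:T\to T'$ maps $\mathcal A_m(T)$ into $\mathcal A_m(T')$ by moving row $t$ to row $\pi(t)$. So realizability passes from $\mathcal A_m(T')$ to $\mathcal A_m(T)$.

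\emph{Step 1. If $|I|\le\kappa$ and each $\mathcal A_{m_i}(T_{\alpha_i})$ is realizable, then so is their union, taken over $T=\bigsqcup_{i\in I}T_{\alpha_i}$.}

Take tight $\eps$-realizations of these sets. Let $J$ be the common linear extension of their first components, and let $F_t:X\to\ell_\infty$ $(t\in T)$ be the rows of their second components. Well-order $T$ in type $\kappa$ so that each node follows its initial segments. We recursively define a rank preserving embedding $\pi$ of each $T_{\alpha_i}$ into itself, with $\pi(\emptyset_i)=\emptyset_i$, and operators $G_t:X\to\ell_\infty$ with $\|G_t\|\le2$.

Suppose we have reached $t\in T_{\alpha_i}$. Let $Z$ be the closed span of the images under $J$ of the rows $\pi(s)$, for $s$ earlier than $t$. Then $\dens Z<\kappa$. Each coordinate $g$ of an earlier $G_s$ determines a countable set of rows of $T_{\alpha_i}$ by Lemma~\ref{tight}(iii). Let $R$ be the set of unused nodes in $S(\pi(t^-))$ of rank $r(t)$ that lie outside all these countable sets. Then $|R|=\kappa$.

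The restrictions $F_v|_Z$ $(v\in R)$ lie in $(B_{Z^*},w^*)^{\N}$, which has a base of size less than $\kappa$. Since $R$ is not a union of fewer than $\kappa$ finite sets, there is $v\in R$ such that every neighbourhood of $F_v|_Z$ contains $F_{v'}|_Z$ for infinitely many $v'\in R$. Choose a free ultrafilter $\mathcal U$ on $R$ along which $F_{v'}|_Z\to F_v|_Z$. Put
$$\pi(t)=v,\qquad G_t=F_v-\lim_{\mathcal U}F_{v'},$$
where the limit is taken weak$^*$ in each coordinate. Then $G_t|_Z=0$.

If $a\in\mathcal A_{m_i}(T_{\alpha_i})$, then $\|F_vJ\pi a-a_t\|\le\eps$, and $\|F_{v'}J\pi a\|\le\eps$ for all but at most one $v'\in R$. Hence $\|G_tJ\pi a-a_t\|\le2\eps$. If $a$ comes from another tree, write $a=a'+a''$, separating the rows earlier than $t$ from those later than $t$. Then $G_tJ\pi a'=0$, and $\|G_tJ\pi a''\|\le2K\eps$ by the definition of $R$ at the later steps. Thus $(J\pi,(G_t)_{t\in T})$ is a $2K\eps$-realization of the union.

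\emph{Step 2. Every $\mathcal A_m(T_\alpha)$ is realizable.}

We use induction on $\alpha$, for all $m$ at once. The case $\alpha=1$ is Lemma~\ref{mazur}, and limit stages follow from Step 1 and (T2). For successors, Step 1 shows that $\mathcal A_m(T_1)\cup\mathcal A_{m+1}(T_\beta)$ is realizable. Each element of $\mathcal A_m(T_\beta^*)$ is a sum of two elements of this union, so (T3) applies.

\emph{Step 3.} Let $\Phi\subset B_{X^*}$ with $|\Phi|<\kappa$, and let $0<\eps\le1/2$. For each $\alpha$ take a tight $\eps$-realization $(J,F)$ of $\mathcal A_0(T_\alpha)$. Choose $\xi<\kappa$ that does not occur in any node of the countable sets given by Lemma~\ref{tight}(iii) for the functionals in $\Phi$. For $b=(\beta_1,\dots,\beta_n)$, restrict $J$ to the chain ending at $((\beta_1,\xi),\dots,(\beta_n,\xi))$. This gives an operator $J^\alpha_b$ on $Y^n=Y_1\oplus_\infty\dots\oplus_\infty Y_n$ with
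$$\tfrac12\|y\|\le\|J_b^\alpha y\|\le2K\|y\|,\qquad\|\phi J_b^\alpha\|\le K\eps\quad(\phi\in\Phi).$$
Lemma~\ref{index} produces an operator on $(\sum Y_n)_{c_0}$ with the same estimates. So this space is abundant, with constant $4K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zfc}\textup{(a)}]
By the Mazurkiewicz--Sierpi\'nski theorem (see \cite{R}), every countable compact space is homeomorphic to an ordinal interval $[0,\gamma]$ with $\gamma<\omega_1$. We show by induction that $C[0,\gamma]$ is abundant. The case $\gamma=0$ is Lemma~\ref{line}. The space $C[0,\gamma+1]$ is $C[0,\gamma]\oplus\R$. If $\gamma_n\uparrow\gamma$, then $C[0,\gamma]$ embeds into $\R\oplus(\sum_nC[0,\gamma_n])_{c_0}$. In both cases Proposition~\ref{sum} applies.
\end{proof}

To reach $C[0,1]$ we need functionals that act along whole branches. Correcting them one node at a time, as in Step 1, would make their norms grow with the length of the branch. We instead make them coherent by taking iterated limits, an idea that goes back to Pe\l czy\'nski \cite{P} and is also used in \cite{AS}. Lemma~\ref{select} then allows a single correction for each tree.

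\begin{proposition}[PFA]\label{cantor}
If $\kappa=\aleph_1$ and $\R$ is abundant in $X$, then $C[0,1]$ embeds into $X$.
\end{proposition}

\begin{proof}
Call a finite subtree $B$ of a tree $T$ \emph{binary} if it has exactly one node of length $1$ and each of its nodes has at most two immediate successors in $B$. Let $\mathcal B(T)$ be the set of functions $a=\sum_{s\in B}c_s\one_s$ with $B$ binary and $\|a\|_\infty\le1$. For such $a$ we have $|c_s|\le2$, and $B$ has at most $2^{n-1}$ nodes of length $n$. An embedding $\pi:T\to T'$ induces the isometry $\one_s\mapsto\one_{\pi s}$. It maps $\mathcal B(T)$ into $\mathcal B(T')$ and satisfies $(\pi a)(\pi t)=a(t)$. So realizability passes from $\mathcal B(T')$ to $\mathcal B(T)$.

\emph{Step 1. If $|I|\le\aleph_1$ and each $\mathcal B(T_{\alpha_i})$ is realizable, then so is $\mathcal B(T)$, where $T=\bigsqcup_{i\in I}T_{\alpha_i}$.}

Take tight $\eps$-realizations $(J_i,F_i)$. For $t\in T_{\alpha_i}$ of rank $0$, let $f_t$ be the $t$th coordinate of $F_i$. For $j\ne i$, let $\nu_{t,j}\in\ell_\infty(T_{\alpha_j})^*$ be given by Lemma~\ref{tight}(ii) for $f_t$ and $J_j$. For $u\in T_{\alpha_i}\cup\{\emptyset_i\}$ of positive rank define, by recursion on the rank, the weak$^*$ limits
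$$f_u=\lim_{t\to\mathcal U_u}f_t,\qquad\nu_{u,j}=\lim_{t\to\mathcal U_u}\nu_{t,j}.$$
Then $\|f_u\|\le1$ and $\|\nu_{u,j}\|\le K$. With the convention $a(\emptyset_i)=0$, we have
\begin{align}
|f_u(J_ia)-a(u)|&\le\eps&&(a\in\mathcal B(T_{\alpha_i})),\label{own}\\
|f_u(J_ja)-\nu_{u,j}(a)|&\le K\eps&&(a\in\mathcal B(T_{\alpha_j}),\ j\ne i).\label{other}
\end{align}
Here \eqref{own} passes to the limit because $a(t)=a(u)$ for all but finitely many $t\in S(u)$.

Write $t\hits s$ if $t\in T_{\alpha_i}$ and $s\in T_{\alpha_j}$ with $i\ne j$, and
$$|(\nu_{t,j}-\nu_{t^-,j})(\one_s)|>\eps\,2^{-|t|}4^{-|s|}.$$
Condition (i) of Lemma~\ref{select} holds because the functions $\one_s$, $s\in S(u)$, are disjointly supported. Condition (ii) holds by the definition of the limits. Let $T_i'$ be the resulting full subtrees.

Let $t\in T_i'$ and $j\ne i$. Telescoping along the initial segments of $t$ gives $|(\nu_{t,j}-\nu_{\emptyset_i,j})(\one_s)|\le\eps4^{-|s|}$ for $s\in T_j'$. So if $a\in\mathcal B(T_{\alpha_j})$ is built on a binary subtree of $T_j'$, then
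$$|(\nu_{t,j}-\nu_{\emptyset_i,j})(a)|\le2\eps\sum_{n\ge1}2^{n-1}4^{-n}=\eps .$$
Put $g_t=f_t-f_{\emptyset_i}$, so that $\|g_t\|\le2$. By \eqref{other}, $|g_t(J_ja)|\le(2K+1)\eps$ for such $a$. By \eqref{own}, $|g_t(J_ia)-a(t)|\le2\eps$ for $a\in\mathcal B(T_{\alpha_i})$. Using (T1), choose embeddings $\pi_i:T_{\alpha_i}\to T_i'$. The maps $J_i\pi_i$ and the functionals $g_{\pi_it}$ form a $3K\eps$-realization of $\mathcal B(T)=\bigcup_i\mathcal B(T_{\alpha_i})$.

\emph{Step 2. Every $\mathcal B(T_\alpha)$ is realizable.}

The case $\alpha=1$ is Lemma~\ref{mazur}, and limit stages follow from Step 1 and (T2). For successors, take by Step 1 an $\eps$-realization $(J,(f_t))$ of $\mathcal B(T_1\sqcup T_\beta)$. The tree $T_\beta^*$ has the same nodes as $T_1\sqcup T_\beta$. Denote its indicators by $\one^*_s$, and put
$$J^*\one_s^*=J\one_s,\qquad f^*_{v_\xi}=f_{v_\xi},\qquad f_t^*=f_{v_\xi}+f_t\quad(t\in C_\xi).$$
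Let $a^*=\sum c_s\one_s^*\in\mathcal B(T_\beta^*)$ and $a=\sum c_s\one_s$. Separating the root from the two subtrees above it gives $a=a_0+2a_1+2a_2$ with $a_0,a_1,a_2\in\mathcal B(T_1\sqcup T_\beta)$. Moreover $a^*(v_\xi)=a(v_\xi)$, and $a^*(t)=a(v_\xi)+a(t)$ for $t\in C_\xi$. So $(J^*,(f_t^*))$ is a $10\eps$-realization of $\mathcal B(T^*_\beta)$, and (T3) applies.

\emph{Step 3.} Let $Y$ be the closed span of the functions $\one_\sigma$ in $\ell_\infty(2^{<\omega})$, the empty sequence included, and let $Y^n=\spn\{\one_\sigma:|\sigma|<n\}$. Then $Y$ is isometric to $C(2^{\le\omega})$. By Milutin's theorem, $C(L)$ is isomorphic to $C[0,1]$ for every uncountable compact metric space $L$ (see \cite{R}), so $Y$ is isomorphic to $C[0,1]$.

For each $\alpha$ take a tight $\frac12$-realization $(J,F)$ of $\mathcal B(T_\alpha)$. For $b=(\beta_1,\dots,\beta_n)$ and $|\sigma|=k<n$ put
$$J_b^\alpha\one_\sigma=J\one_s,\qquad s=((\beta_1,0),(\beta_2,\sigma_1),\dots,(\beta_{k+1},\sigma_k)).$$
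These nodes $s$ form a binary subtree, so $\frac12\|y\|\le\|J^\alpha_by\|\le2K\|y\|$ on $Y^n$. By Lemma~\ref{index}, $Y$ embeds into $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(a)}]
By Theorem~\ref{tod}, $X$ satisfies the hypothesis of Theorem~\ref{zfc}. Hence $D(X)=\infty$. If $X$ is elastic, apply Lemma~\ref{line} and Proposition~\ref{cantor}.
\end{proof}

\section{An Asplund space whose isomorphism class is bounded}

We build $X$ so that every equivalent norm is almost a multiple of the original one on a complemented subspace with separable quotient, and this subspace absorbs the renormed complement. The first property comes from James's argument that $c_0$ is not distortable \cite{J}, applied to vectors predicted by $\diamondsuit$. The use of $\diamondsuit$ is in the spirit of Ostaszewski \cite{O}. A Boolean analogue is the algebra of Bonnet and Rubin \cite{BR}, which is isomorphic to all its uncountable subalgebras.

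Sums of bounded disjointly supported sequences in $\ell_\infty$ are taken coordinatewise. For each $\alpha<\omega_1$ we shall choose a sequence $(E_{\alpha,k})_{k\ge1}$ of disjointly supported nonzero closed subspaces of $\ell_\infty$ with separable duals. Put
\begin{gather*}
W_\alpha^m=\Big\{\sum_{k\ge m}e_k:e_k\in E_{\alpha,k},\ \sup_k\|e_k\|<\infty\Big\},\qquad W_\alpha=W_\alpha^1,\\
Z_\alpha=\spn\bigcup_{\beta<\alpha,\ k\ge1}E_{\beta,k},\qquad X_\alpha=\overline{Z_\alpha},\qquad\mathcal V_\alpha=\{W_\beta^m:\beta<\alpha,\ m\ge1\}.
\end{gather*}
The requirements at stage $\alpha$ are:
\begin{itemize}
\item[(A)] $\|z+w\|\ge\|w\|$ for $z\in X_\alpha$ and $w\in W_\alpha$;
\item[(B)] $W_\alpha\subset Z_\beta+W_\beta$ for $\beta<\alpha$;
\item[(C)] every $V\in\mathcal V_\alpha$ contains $W_\alpha^m$ for some $m$.
\end{itemize}

\begin{lemma}\label{tower}
Let $0<\delta\le\omega_1$, and suppose that \textup{(A)--(C)} hold for all $\alpha<\delta$.
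\begin{itemize}
\item[(i)] $\mathcal V_\delta$ is directed downwards. Each $x\in Z_\delta$ is disjoint from all the vectors in some $V\in\mathcal V_\delta$.
\item[(ii)] For $\beta<\delta$ we have $Z_\delta\subset Z_\beta+W_\beta$ and $X_\delta=X_\beta\oplus(X_\delta\cap W_\beta)$. For $V\in\mathcal V_\delta$, the space $Z_\delta\cap V$ is dense in $X_\delta\cap V$.
\item[(iii)] If $\delta<\omega_1$, then $X_\delta^*$ is separable.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from (C), since $E_{\beta,k}$ is disjoint from $W_\beta^{k+1}$.

The inclusion in (ii) follows from (B). By (A), $X_\beta+W_\beta$ is a closed direct sum, which gives the decomposition. For $V=W_\beta^m$, the formula $Q_V(z+\sum_ke_k)=\sum_{k\ge m}e_k$ defines a contractive projection of $X_\beta+W_\beta$ onto $V$. If $x\in Z_\delta$, then $x-Q_Vx\in Z_{\beta+1}$. So $Q_V$ maps $Z_\delta$ into itself, and the density assertion follows.

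We prove (iii) by induction on $\delta$. The kernel of $Q_V$ is $X_\beta\oplus E_{\beta,1}\oplus\dots\oplus E_{\beta,m-1}$, which has separable dual. For $f\in X_\delta^*$ we have $\inf_{V\in\mathcal V_\delta}\|f|_{X_\delta\cap V}\|=0$. Otherwise (i) and (ii) would give disjoint unit vectors $u_n\in Z_\delta$ with $\inf_nf(u_n)>0$, which is impossible because their finite sums have norm one. So $f$ is a norm limit of functionals $f\circ(\mathrm{Id}-Q_V)$. Since $\mathcal V_\delta$ is countable, $X_\delta^*$ is separable.
\end{proof}

\subsection*{The construction}
Assume $\diamondsuit$. Then the continuum hypothesis holds. Enumerate $\ell_\infty$ as $\{y_\xi:\xi<\omega_1\}$, and put $\Omega=\R^2\times\omega_1\times\N$. Fix functions $h_\delta:\delta\to\Omega$ such that every $h:\omega_1\to\Omega$ satisfies $h|_\delta=h_\delta$ for stationarily many $\delta$.

Let $E_{0,k}$ be the span of the $k$th unit vector. Now let $0<\delta<\omega_1$ and suppose the earlier stages are complete. A \emph{task at $\delta$} is a triple $(p_0,p_1,V)$, where $p_0,p_1$ are equivalent norms on $X_\delta$, $V\in\mathcal V_\delta$, and
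\begin{equation}\label{task}
\sup\{p_i(x):x\in Z_\delta\cap V',\ \|x\|=1\}\ge1\qquad(V'\in\mathcal V_\delta,\ i=0,1).
\end{equation}
Say that $h_\delta$ \emph{describes} the task $(p_0,p_1,W_\beta^m)$ if the vectors $y_\xi\in X_\delta$ with $\xi<\delta$ are dense in $X_\delta$, and $h_\delta(\xi)=(p_0(y_\xi),p_1(y_\xi),\beta,m)$ for each of them. At most one task is described. Let $(p_0,p_1,V)$ be that task if it exists, and $(\|\cdot\|,\|\cdot\|,W_0)$ otherwise.

By Lemma~\ref{tower}(i) and \eqref{task}, there are disjoint unit vectors $u_n\in Z_\delta\cap V$ such that every $V'\in\mathcal V_\delta$ contains all but finitely many of them, and $p_i(u_n)>1-1/n$ when $n\equiv i\pmod2$. For $n\equiv i$ choose $f_n\in X_\delta^*$ with $f_n\le p_i$ and $f_n(u_n)=p_i(u_n)$. Passing to subsequences of the even terms and of the odd terms, we may assume that $(f_{2n})$ and $(f_{2n+1})$ both converge weak$^*$ in $X_\delta^*$.

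Let $E$ be the $c_0$-sum of countably many copies of $(X_\delta,p_0)\oplus_\infty(X_\delta,p_1)$. It has separable dual by Lemma~\ref{tower}(iii). Let $\Psi\subset B_{E^*}$ be countable, symmetric and $1$-norming. Choose a sequence $(k_n,\psi_n)$ that takes each value in $\N\times\Psi$ at infinitely many even and infinitely many odd $n$. Define
$$E_{\delta,k}=\Big\{\sum_{n:\,k_n=k}\psi_n(e)u_n:e\in E\Big\}.$$
These spaces are disjointly supported and isometric to $E$. Every $w\in W_\delta$ has the form $\sum a_nu_n$ with $\|w\|=\sup|a_n|$, and
\begin{itemize}
\item[($*$)] for each $l$, both $a_l$ and $-a_l$ occur as $a_n$ for infinitely many even and infinitely many odd $n$.
\end{itemize}

We check the requirements. An element of $Z_\delta$ is disjoint from all but finitely many $u_n$, so ($*$) gives (A). Next, if $W_\beta^m\in\mathcal V_\delta$ contains $u_n$ for all $n$ in a set $P$, then it contains every bounded sum $\sum_{n\in P}a_nu_n$. Indeed, for each $k$ all but finitely many $u_n$ lie in $W_\beta^{k+1}$, so only finitely many of them contribute to the component in $E_{\beta,k}$. This has three consequences. First,
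\begin{equation}\label{inside}
W_\delta\subset V.
\end{equation}
Second, $W_\delta\subset Z_\delta+W_\beta\subset Z_\beta+W_\beta$ for $\beta<\delta$, which is (B). Third, (C) holds, because $W_\delta^m$ involves only those $u_n$ with $k_n\ge m$. This completes stage $\delta$.

\begin{proof}[Proof of Theorem~\ref{main}\textup{(b)}]
Let $X=X_{\omega_1}=\bigcup_{\delta<\omega_1}X_\delta$. The chain is strictly increasing by (A), so $\dens X=\aleph_1$. Every separable subspace of $X$ lies in some $X_\delta$ and therefore has separable dual. Thus $X$ is Asplund and contains neither $\ell_1$ nor $C[0,1]$. It remains to show that $D(X)\le9$, which implies that $X$ is elastic.

Let $p_0,p_1$ be equivalent norms on $X$, and let $0<\eps<1$. Multiply the norms by constants so that
$$\inf_{V'\in\mathcal V_{\omega_1}}\ \sup\{p_i(x):x\in X\cap V',\ \|x\|=1\}=1\qquad(i=0,1).$$
By directedness there is $V=W_\beta^m$ with
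\begin{equation}\label{upper}
p_i(x)\le(1+\eps)\|x\|\qquad(x\in X\cap V,\ i=0,1).
\end{equation}
For each $\gamma<\omega_1$ there is $\gamma'<\omega_1$ with two properties. The set $\{y_\xi:\xi<\gamma'\}$ contains a dense subset of $X_\gamma$. For all $V'\in\mathcal V_\gamma$ and $i=0,1$, the supremum of $p_i$ on the unit sphere of $Z_{\gamma'}\cap V'$ is at least $1$; here we use Lemma~\ref{tower}(ii). The limit ordinals $\delta>\beta$ closed under $\gamma\mapsto\gamma'$ form a closed unbounded set. Put $h(\xi)=(p_0(y_\xi),p_1(y_\xi),\beta,m)$ if $y_\xi\in X$, and define $h(\xi)$ arbitrarily otherwise. Choose $\delta$ in the closed unbounded set with $h|_\delta=h_\delta$. Then the task used at stage $\delta$ was $(p_0|_{X_\delta},p_1|_{X_\delta},V)$. Let $u_n$, $f_n$ and $E$ be the objects chosen at that stage.

Put $Y=X\cap W_\delta$. By Lemma~\ref{tower}(ii) and \eqref{inside}, $X=X_\delta\oplus Y$ and $Y\subset V$. Fix $i\in\{0,1\}$. We claim that
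\begin{equation}\label{lower}
p_i(z+w)\ge(1-\eps)\|w\|\qquad(z\in X_\delta,\ w\in Y).
\end{equation}
Assume that $w=\sum a_nu_n$ has norm one. For $n\equiv i$, extend $f_n$ to $X$ keeping $f_n\le p_i$, and let $w_n=w-a_nu_n$. The vectors $u_n\pm w_n$ lie in $X\cap V$ and have norm one. By \eqref{upper}, $f_n(u_n)+|f_n(w_n)|\le1+\eps$, so $|f_n(w_n)|\le\eps+1/n$.

Let $a=|a_l|$ for some $l$. By ($*$) there are arbitrarily large $n,n'\equiv i$ with $a_n=a$ and $a_{n'}=-a$. For these,
$$2p_i(z+w)\ge(f_n-f_{n'})(z+w)\ge(f_n-f_{n'})(z)+2a-2\eps-\frac2n-\frac2{n'}.$$
The first term on the right tends to $0$ by weak$^*$ convergence on $X_\delta$. So $p_i(z+w)\ge a-\eps$. Taking the supremum over $l$ proves \eqref{lower}.

By \eqref{upper} and \eqref{lower},
$$p_i(z)\le p_i(z+w)+(1+\eps)\|w\|\le\frac2{1-\eps}\,p_i(z+w).$$
Therefore the norm $q_i(z+w)=\max\{\frac12p_i(z),\|w\|\}$ satisfies
$$(1-\eps)q_i\le p_i\le(3+\eps)q_i .$$
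The space $(X,q_i)$ is isometric to $(X_\delta,p_i)\oplus_\infty Y$. On the other hand, $Y=E_{\delta,1}\oplus_\infty(X\cap W_\delta^2)$, and $E_{\delta,1}$ is isometric to $E$, which is isometric to $(X_\delta,p_i)\oplus_\infty E$. Hence $(X,q_i)$ is isometric to $Y$, for both $i=0$ and $i=1$. It follows that
$$d\big((X,p_0),(X,p_1)\big)\le\Big(\frac{3+\eps}{1-\eps}\Big)^2 .$$
Since $\eps$ was arbitrary, $D(X)\le9$.
\end{proof}

\end{document}
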